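\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\Qr}{Q_{\mathrm{rec}}}
\newcommand{\Qa}{Q_{\mathrm{adv}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Every nonconstant periodic medium pins]{Every nonconstant periodic medium pins the Bernoulli free boundary in the plane}
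\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonconstant smooth periodic medium produces contact angle hysteresis in the planar one-phase Bernoulli problem. Each closed half-circle of normal directions contains a rational direction with a nontrivial pinning interval, and no shorter arc has this property for all media. No sign, smallness, sparsity or genericity is assumed. In variational terms this is a rigidity theorem of Hopf type: if plane-like minimizers of the Alt--Caffarelli energy foliate the plane in every direction, then the medium is constant. The main step shows that when a stable free boundary is turned continuously about one of its points, its normal at that point turns more slowly than its normal at infinity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the one-phase Bernoulli problem in the plane,
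\begin{equation}\label{e.main}
\begin{cases}
\Delta u=0 & \hbox{in } \{u>0\},\\
|\grad u|=Q(x) & \hbox{on } \partial\{u>0\},
\end{cases}
\end{equation}
where $u\geq 0$ and the coefficient $Q:\R^2\to(0,\infty)$ is smooth and periodic with respect to a lattice $\LL$. The problem models a thin drop on a chemically patterned surface. The function $u$ is the height of the liquid, the free boundary is the contact line, and $Q$ encodes Young's angle. On a uniform surface a straight contact line is in equilibrium at just one slope. On a patterned surface it may be held in place over a whole range of macroscopic slopes. This is contact angle hysteresis, and it is measured as follows.

\begin{definition}\label{d.pinned}
A number $\alpha>0$ is a \emph{pinned slope} in the direction $e\in S^1$ if \eqref{e.main} has a viscosity solution in $\R^2$ with $\sup_{\{u>0\}}|u(x)-\alpha\, x\cdot e|<\infty$. The pinned slopes form a closed interval $[\Qr(e),\Qa(e)]$, the \emph{pinning interval}; see \cite{F,FK2}. A direction is \emph{rational} if it is orthogonal to a nonzero vector of $\LL$.
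\end{definition}

Hysteresis is attributed to the heterogeneity of the surface. It has been proved for several classes of media, most recently for dilute arrays of defects by Feldman and Kim \cite{FK1,FK2}. The question behind these results is whether heterogeneity is by itself enough. Could a pattern be designed so that the contact line slides over it freely, whatever its orientation? We show that this is impossible.

\subsection{Main results}
We write $\langle\cdot\rangle$ for the mean over a period cell.

\begin{theorem}\label{t.main}
Let $Q:\R^2\to(0,\infty)$ be smooth, periodic and not constant. Then every closed half-circle of $S^1$ contains a rational direction $e$ such that
\[
\Qr(e)<\langle Q^2\rangle^{1/2}<\Qa(e).
\]
In this direction every slope close enough to $\langle Q^2\rangle^{1/2}$ is attained by a classical solution of \eqref{e.main}.
\end{theorem}

The length of the arc is optimal. A laminar medium $Q(x\cdot e_0)$ has hysteresis only in the two directions $\pm e_0$ \cite{F,FK2}, so an open half-circle can be free of it. The theorem applies in particular to a periodic array of copies of any smooth defect, whatever its sign, strength and spacing, provided the resulting medium is not constant.

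The theorem is a rigidity statement for the energy
\[
J(u;U)=\int_U|\grad u|^2+Q^2\one_{\{u>0\}}\,dx.
\]
Call a rational direction \emph{foliated} if the free boundaries of the periodic minimizers with that direction cover the plane; the precise definition is in Section~\ref{s.periodic}. We show that a rational direction which is not foliated has hysteresis, and that $Q$ is constant if all rational directions in a closed half-circle are foliated. By uniformization, $J$ is also the energy $\int(|\grad u|_g^2+\one_{\{u>0\}})\,d\mathrm{vol}_g$ on the universal cover of a general Riemannian two-torus. So only flat tori are foliated by minimizing free boundaries in every direction.

Our second result describes what happens over any arc of foliated directions. Identify $\R^2$ with $\C$ and put $e_\theta=ie^{i\theta}$.

\begin{theorem}\label{t.rotation}
Let $Q$ be as in Theorem~\ref{t.main}. Let $I\subset\R$ be a compact interval of positive length such that every rational direction $e_\theta$ with $\theta\in I$ is foliated. Then for every $\theta\in I$ the plane is foliated by the free boundaries of global minimizers which stay at bounded distance from $\langle Q^2\rangle^{1/2}(x\cdot e_\theta)_+$. The inward normal at $x$ is $e_{\nu_\theta(x)}$, where $\nu$ is continuous on $I\times\R^2$, and
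\begin{equation}\label{e.rotation}
0<\nu_{\theta_2}(x)-\nu_{\theta_1}(x)<\theta_2-\theta_1
\qquad\hbox{for all $x\in\R^2$ and all $\theta_1<\theta_2$ in $I$.}
\end{equation}
\end{theorem}

If all directions were foliated, a full turn of $\theta$ would give a full turn of $\nu_\theta(x)$, which \eqref{e.rotation} forbids. For a half-turn the contradiction comes from a tangency between two opposite foliations.

To prove \eqref{e.rotation} we turn the free boundary about $x$ at unit angular speed. In conformal coordinates the resulting Jacobi field is $\re(\zeta H(\zeta))$, where $H$ is holomorphic in the upper half-plane and $\re H\geq0$. The value $H(0)=1$ is the angular speed at $x$, and $\re H(iR)$ is the angular speed at distance $R$. We then test the stability inequality with $\re H$, which on the boundary is the Jacobi field divided by the coordinate. The coefficient $Q$ drops out, the remaining integrals can be computed by residues, and the result is $\liminf_{R\to\infty}\re H(iR)\geq1$. Equality holds only for $H\equiv1$.

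\subsection{Comparison with previous literature}
The idea that defects cause hysteresis goes back to Joanny and de Gennes \cite{JdG}. Rigorous examples include laminar media \cite{CLee,CM,Kim}, a medium with pinning in every direction \cite{F}, and a discrete model \cite{FS}. The closest work is that of Feldman and Kim. From the far-field expansion around a single defect \cite{FK1} they derive in \cite{FK2} the asymptotics of the pinning interval of a dilute array. They conclude that it is nontrivial at rational directions if the defect has a sign, or has nonzero integral and small Lipschitz constant. Their results are quantitative and hold in all dimensions, but concern special media. Theorem~\ref{t.main} is qualitative and is confined to the physical dimension, where it covers every smooth periodic medium. We do not know whether it extends to higher dimensions or to rough coefficients.

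The model for our rigidity statement is Hopf's theorem that a two-torus without conjugate points is flat \cite{Hopf}. Its analogue for the plane-like minimizers of Moser \cite{Moser} was raised by Bangert \cite{Ba95} and by Bialy and MacKay \cite{BM}; see \cite{MNS,Nguyen} for recent work on minimal hypersurfaces. Hopf integrates a Riccati equation against the Liouville measure. For a partial differential equation the phase space is infinite dimensional and no such measure is at hand. Our proof uses none, and it assumes no regularity of the foliations with respect to the direction.

Several of our tools are classical. The ordering of plane-like minimizers follows \cite{Moser,CdlL}, and the link between gaps and pinning is familiar from Aubry--Mather theory. The irrational case of Proposition~\ref{p.unique} adapts Bangert's uniqueness theorem \cite{Ba87}, and the rational case uses Weierstrass's field theory. The conformal form of \eqref{e.main} is Beurling's \cite{Beurling}, and \eqref{e.loewner} is an equation of Loewner--Kufarev type. To our knowledge the inequality for Jacobi fields, Proposition~\ref{p.jacobi}, and its use in a degree argument are new.

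\subsection{Outline of the paper}
Section~\ref{s.prelim} recalls the theory of minimizers. Section~\ref{s.periodic} shows that a gap in the family of periodic minimizers produces hysteresis. Section~\ref{s.foliations} builds a continuous family of foliations over an arc without gaps. Section~\ref{s.turning} derives both theorems from Proposition~\ref{p.jacobi}, which is proved in Section~\ref{s.jacobi}.

\section{Setting and preliminary results}\label{s.prelim}

\subsection{Notation}
Multiplying $u$ and $Q$ by the same constant, we assume from now on that
\[
\langle Q^2\rangle=1.
\]
We write $\Omega_u=\{u>0\}$ and $\Gamma_u=\partial\Omega_u$. The upper half-plane is $\HH=\{\zeta=\xi+i\eta:\eta>0\}$, and $B_R^+=B_R\cap\HH$. Constants depend on $Q$ and $\LL$, and on further parameters where indicated. If $g$ is holomorphic in $\HH$ with values in a half-plane bounded by a line through $0$, the Schwarz lemma gives
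\begin{equation}\label{e.schwarz}
|g(\zeta)|\leq C\,T\eta^{-1}|g(iT)|\qquad\hbox{for }\zeta\in B_{3T}^+ .
\end{equation}

\subsection{Minimizers}
Let $a$ be a smooth function with bounded derivatives, bounded between two positive constants. Write $J_a$ for the energy with $Q^2$ replaced by $a$. A \emph{minimizer} in an open subset of the plane, or of a flat cylinder, minimizes $J_a$ under compactly supported perturbations. A \emph{global minimizer} is a minimizer of $J$ in $\R^2$. We use the following facts from \cite{AC,KN}; see also \cite{V}.
\begin{enumerate}[label=(M\arabic*)]
\item A minimizer $u$ in $B_{2r}(x)$ is subharmonic, and harmonic in $\Omega_u$. If $u(x)=0$ then $|\grad u|\leq C$ in $B_r(x)$. If $x\in\overline{\Omega_u}$ then $\sup_{B_r(x)}u\geq cr$. The constants do not depend on $r$.
\item In two dimensions $\Omega_u$ lies locally on one side of a smooth curve, $u$ is smooth up to $\Gamma_u$, and $|\grad u|=\sqrt a$ there. The estimates are uniform at free boundary points a fixed distance from the boundary of the domain.
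\item A locally bounded sequence of minimizers has a subsequence converging locally uniformly to a minimizer. The free boundaries, and the functions up to their free boundaries, converge locally smoothly.
\end{enumerate}

\subsection{Ordering}
We call $u$ \emph{plane-like} with direction $e$ if $u-(x\cdot e)_+$ is bounded and $u=0$ where $x\cdot e$ is sufficiently negative. A plane-like solution has connected positivity set. Indeed $u$ would be bounded on a second component, which would lie in a strip, and this contradicts the Phragm\'en--Lindel\"of principle.

\begin{lemma}\label{l.order}
Let $u,u'$ be plane-like classical solutions of \eqref{e.main}.
\begin{enumerate}[label=(\roman*)]
\item If $u\leq u'$ near a point $x\in\overline{\Omega_u}$ and $u(x)=u'(x)$, then $u\equiv u'$.
\item Suppose the directions agree and $\max(u,u')$ is harmonic where it is positive. Then $u\leq u'$ or $u'\leq u$.
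\item The same conclusion holds if the directions agree, $u$ is a global minimizer, and for $R\to\infty$ there are $w_R\geq0$ and balls $B\supset B_R$ with
\[
w_R=\max(u,u')\hbox{ in }B_R,\quad w_R=u\hbox{ outside }B,\quad J(w_R;B)\leq J(u;B)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $x\in\Gamma_u$ then $\grad u(x)=\grad u'(x)$. By the strong maximum principle or Hopf's lemma, $u=u'$ on an open subset of $\Omega_u\cap\Omega_{u'}$. They then agree on a component of this intersection. Both vanish on the boundary of that component, so it equals each of the connected sets $\Omega_u$ and $\Omega_{u'}$.

(ii) On some ball in $\Omega_u\cap\Omega_{u'}$ the maximum equals one of the functions, say $u'$. By unique continuation it equals $u'$ on $\Omega_{u'}$. So $\Omega_u$ does not meet $\Gamma_{u'}$, whence $\Omega_u\subset\Omega_{u'}$ and $u\leq u'$.

(iii) A perturbation lowering the energy of $\max(u,u')$ could be inserted into $w_R$, against the minimality of $u$. So $\max(u,u')$ is a minimizer and (ii) applies.
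\end{proof}

\section{Periodic minimizers and hysteresis}\label{s.periodic}

Fix a rational direction $e$ and a nonzero $\tau\in\LL$ orthogonal to it. Put $y=x\cdot e$ and $\mathcal C=\R^2/\Z\tau$. We write $\bar w(y)$ for the mean of $w$ over the circle at height $y$, and we divide integrals over $\mathcal C$ by $|\tau|$. A minimizer on $\mathcal C$ has \emph{slope} $\alpha$ if it vanishes for very negative $y$ and $u-\alpha y$ is bounded for large $y$.

\subsection{Existence and ordering}

\begin{lemma}\label{l.existence}
\begin{enumerate}[label=(\roman*)]
\item $J$ has a minimizer on $\mathcal C$ with slope $1$.
\item Suppose $\int_0^t\bar a\,dy=t-\mu|t|+O(1)$ for $t\in\R$, where $0<\mu<1$. If $|\alpha^2-1|\leq\mu/2$, then $J_a$ has a minimizer on $\mathcal C$ with slope $\alpha$. Its free boundary lies in a strip $|y|\leq C$ independent of $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
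Constants here may depend on $\tau$ and $a$. In case (i) take $a=Q^2$, $\mu=0$ and $\alpha=1$. For large $T$ let $u$ minimize $J_a$ on $\{y<T\}$ with $u=\alpha T$ on $\{y=T\}$. By comparison with the planar minimizers for constant coefficients, $\Gamma_u$ lies in $\{-CT\leq y\leq(1-c)T\}$.

Let $y_0\leq y_1$ be the lowest and highest levels meeting $\Gamma_u$. The function $\bar u$ is convex and vanishes below $y_0$. By (M1), $\bar u(y_0+1)\geq c$, so $\bar u'\geq c$ above $y_0+1$. By (M1) and Harnack's inequality, $\bar u(y_1)\leq C$. Hence $y_1-y_0\leq C$. Comparing the energy of $u$ with that of $\alpha y_+$ gives
\[
\frac{\alpha^2T^2}{T-y_0}+\int_{y_1}^T\bar a\,dy\leq\alpha^2T+\int_0^T\bar a\,dy,
\]
and therefore
\[
\frac{\alpha^2y_0^2}{T-y_0}+(\alpha^2-1)y_0+\mu|y_0|\leq C.
\]
So $|y_0|\leq C\sqrt T$ in case (i), and $|y_0|\leq C$ in case (ii). Above $y_1$ the function $\bar u$ is affine, with slope tending to $\alpha$ as $T\to\infty$. In case (i) translate by a lattice vector to make $y_0$ bounded. A limit as $T\to\infty$, given by (M3), is the required minimizer.
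\end{proof}

Let $\mathcal A$ be the class of $w\geq0$ in $H^1_{\rm loc}(\mathcal C)$ which vanish for very negative $y$, and for which $w-y-S(w)$ and its gradient decay exponentially as $y\to\infty$, for some constant $S(w)$. Minimizers with slope $1$ belong to $\mathcal A$. On $\mathcal A$ define
\[
E_a(w)=\lim_{T\to\infty}\Big[J_a(w;\{y<T\})-2\bar w(T)+T-\int_0^T\bar a\,dy\Big],\qquad E=E_{Q^2}.
\]
For large $T$ the derivative of the bracket is the mean of $|\grad w-e|^2$ at height $T$. So the limit exists, and interpolating linearly between two elements of $\mathcal A$ over $T<y<2T$ costs only $O(1/T)$. It follows that \emph{the minimizers of $J_a$ on $\mathcal C$ with slope $1$ are exactly the minimizers of $E_a$ over $\mathcal A$.}

\begin{definition}
Take $\tau$ primitive. A \emph{periodic minimizer} with direction $e$ is a minimizer of $E$ over $\mathcal A$, lifted to $\R^2$. The direction $e$ is \emph{foliated} if every point of $\R^2$ lies on the free boundary of one of them.
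\end{definition}

\begin{lemma}\label{l.periodic}
The periodic minimizers with direction $e$ form a nonempty set, invariant under $\LL$, on which $u\leq u'$ if and only if $S(u)\leq S(u')$. Each is a global minimizer and satisfies
\begin{equation}\label{e.birkhoff}
u(\cdot+k)\geq u\qquad\hbox{for all $k\in\LL$ with $k\cdot e>0$.}
\end{equation}
There is $M$, independent of $e$, such that for every $x_0\in\Gamma_u$
\begin{equation}\label{e.planelike}
|u(x)-(x-x_0)\cdot e|\leq M\hbox{ in }\overline{\Omega_u},\qquad \{(x-x_0)\cdot e>M\}\subset\Omega_u .
\end{equation}
\end{lemma}

\begin{proof}
We have $E(\max(u,u'))+E(\min(u,u'))=E(u)+E(u')$. So the maximum of two minimizers is a minimizer, and they are ordered by Lemma~\ref{l.order}(ii). For large $y$ their difference is harmonic, has one sign, and has mean $S(u')-S(u)$. They therefore coincide if $S(u)=S(u')$. Since $S(u(\cdot+k))=S(u)+k\cdot e$, we get \eqref{e.birkhoff}.

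The same reasoning applies with $n\tau$ in place of $\tau$, and shows that a minimizer on the larger cylinder equals its translate by $\tau$. So the minimum of $E$ is the same on all these cylinders. A periodic minimizer thus minimizes on each of them, and is a global minimizer.

If $u(x_1)=0$, then $u(x_1-k)=0$ whenever $k\cdot e>0$. By the Lipschitz bound in (M1), $u\leq C$ on $\{(x-x_1)\cdot e\leq0\}$. By nondegeneracy, $u=0$ on $\{(x-x_1)\cdot e\leq-C'\}$. Hence $\Gamma_u$ lies in a strip of width $C'$. The Lipschitz bound and the maximum principle above this strip give \eqref{e.planelike}.
\end{proof}

\subsection{A gap produces hysteresis}

\begin{proposition}\label{p.gap}
If the rational direction $e$ is not foliated, then every $\alpha$ close to $1$ is the slope of a $\tau$-periodic classical solution of \eqref{e.main}. In particular $\Qr(e)<1<\Qa(e)$.
\end{proposition}

\begin{proof}
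The union of the free boundaries of the periodic minimizers is $\LL$-invariant, and it is closed by (M3) and \eqref{e.planelike}. So there is a smooth $\LL$-periodic function $\beta\not\equiv0$, with $0\leq\beta\leq\frac12\min Q^2$, whose support misses this union. Fix a periodic minimizer $u_0$ and set
\[
a=Q^2-\beta\ \hbox{ in }\Omega_{u_0},\qquad a=Q^2+\beta\ \hbox{ elsewhere.}
\]
Then $a$ is smooth and Lemma~\ref{l.existence}(ii) applies with $\mu=\langle\beta\rangle$. Let $u_\alpha$ be the minimizers it provides.

Any limit $u$ of $u_\alpha$ as $\alpha\to1$ minimizes $J_a$ on $\mathcal C$ with slope $1$. Hence
\[
0\geq E_a(u)-E_a(u_0)=E(u)-E(u_0)+\int_{\mathcal C}\beta\,|\one_{\Omega_u}-\one_{\Omega_{u_0}}|.
\]
So $u$ is a periodic minimizer, and $\Gamma_u$ misses the support of $\beta$. By the convergence of free boundaries, $\Gamma_{u_\alpha}$ also misses it for $\alpha$ close to $1$. Then $|\grad u_\alpha|=\sqrt a=Q$ on $\Gamma_{u_\alpha}$.
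\end{proof}

\section{Foliations over an interval of directions}\label{s.foliations}

In this section and the next, $I$ is a compact interval of positive length such that every rational direction $e_\theta$, $\theta\in I$, is foliated.

Consider one such rational direction. By compactness $S$ maps the periodic minimizers onto a closed subset of $\R$, unbounded in both directions. A gap in this set would give two consecutive minimizers, and by Lemma~\ref{l.order}(i) there would be points between their free boundaries. So we may label the minimizers as $u_s$, $s\in\R$, with $S(u_s)=s$, and $u_s$ depends continuously on $s$. By Lemma~\ref{l.order}(i), for $x\in\R^2$ and $z\geq0$ there is exactly one $s=\sigma(x,z)$ such that
\begin{equation}\label{e.label}
x\in\overline{\Omega_{u_s}}\quad\hbox{and}\quad u_s(x)=z.
\end{equation}
The function $\sigma$ is continuous, and $\sigma(x,z)-z+x\cdot e$ is bounded.

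For a general $\theta\in I$, let $\MM_\theta$ be the set of nonzero locally uniform limits of periodic minimizers with directions $e_{\theta_n}$, where $\theta_n\in I$ and $\theta_n\to\theta$. Its elements are global minimizers satisfying \eqref{e.birkhoff} and \eqref{e.planelike} with $e=e_\theta$. The set $\MM_\theta$ is $\LL$-invariant, and its free boundaries cover the plane. The pairs $(\theta,u)$ with $u\in\MM_\theta$ and $\Gamma_u$ meeting a given compact set form a compact set.

\subsection{Conformal parametrization}

\begin{lemma}\label{l.conformal}
Let $u\in\MM_\theta$ and $x_0\in\Gamma_u$. There is a unique conformal map $F:\HH\to\Omega_u$, extending to a diffeomorphism of the closures, with $F(0)=x_0$ and $u(F(\zeta))=\eta$. It satisfies
\begin{equation}\label{e.beurling}
|F'|\,Q(F)=1\quad\hbox{on }\R .
\end{equation}
Moreover $c\leq|F'|\leq C$, each higher derivative of $F$ is uniformly bounded, and
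\begin{equation}\label{e.Fasymp}
|F'(\zeta)-e^{i\theta}|\leq\frac C{1+\eta},\qquad |F(\zeta)-x_0-e^{i\theta}\zeta|\leq C\log(2+|\zeta|).
\end{equation}
\end{lemma}

We call $F$ the \emph{parametrization} of $u$ based at $x_0$, and write $\Psi=F^{-1}$.

\begin{proof}
First let $u=u_s$ be a periodic minimizer. If $\{u=0\}$ had a compact component, then $\sigma(\cdot,0)$ would have a local maximum on it. This is impossible, because each point of $\Gamma_{u_{s'}}$ is a limit of points outside $\overline{\Omega_{u_{s'}}}$, where $\sigma(\cdot,0)>s'$. As $\Omega_u$ is connected, $\Gamma_u$ is therefore a single periodic curve.

Let $F$ be a Riemann map with $F(0)=x_0$ and $F(\infty)=\infty$. Then $u\circ F$ is positive and harmonic and vanishes on $\R$, so after a dilation it equals $\eta$. Thus $|F'|=1/|\grad u(F)|$, which gives \eqref{e.beurling}. The harmonic function $\log|F'|$ is bounded by periodicity, so $\min Q\leq1/|F'|\leq\max Q$. The higher derivatives are bounded by (M2) and interior estimates. By \eqref{e.planelike} the harmonic function $\im(e^{-i\theta}(F-x_0)-\zeta)$ is bounded by $M$. This gives the first bound in \eqref{e.Fasymp}. The second follows by integrating along the polygon through $0$, $i|\zeta|$, $\xi+i|\zeta|$ and $\zeta$.

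These bounds pass to limits. A limit map $F$ is univalent and proper, and $u\circ F=\eta$. So its image is open and relatively closed in the connected set $\Omega_u$, and equals it. The boundary behavior follows from (M2). Finally, $\im\Psi=u$ and $\Psi(x_0)=0$ determine $\Psi$.
\end{proof}

The next lemma carries interior bounds on a difference up to the boundary.

\begin{lemma}\label{l.linear}
Let $F_1,F_2$ be any two parametrizations as above and $W=F_2-F_1$. Let $R,N\geq1$. If $|W|\leq\ep\eta^{-N}$ in $B_{3R}^+$, then $\|W\|_{C^k(B_R^+)}\leq C(k,N,R)\,\ep$ for every $k$.
\end{lemma}

\begin{proof}
The derivatives of $W$ are bounded, so we may assume $\ep$ is small. Then $W$ is small in $B_{2R}^+$, and by interpolation $|W'|\leq\frac12|F_1'|$ there. Subtracting the logarithms of \eqref{e.beurling} gives $\re(AW')=-b\cdot W$ on $(-2R,2R)$, where
\[
A=\int_0^1\frac{d\lambda}{F_1'+\lambda W'},\qquad b=\int_0^1(\grad\log Q)(F_1+\lambda W)\,d\lambda .
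\]
Both coefficients have bounded derivatives, and $A$ is holomorphic and bounded away from $0$. Apply the Schauder estimates for the Dirichlet problem to the harmonic function $\re(AW')$. With the Cauchy--Riemann equations they bound the $C^{k+1,1/2}$ norm of $W$ by its $C^{k,1/2}$ norm in a larger half-disc. The usual interpolation argument then gives
\begin{equation}\label{e.schauder}
\delta^k|D^kW(\zeta)|\leq C(k,R)\sup_{B_\delta(\zeta)\cap\HH}|W|\qquad\hbox{if $\zeta\in\overline\HH$ and $B_\delta(\zeta)\subset B_{2R}$.}
\end{equation}

Let $m$ be the maximum of $(2R-|\zeta|)^N|W|$ over $\overline{B_{2R}^+}$. Let it be attained at $\zeta_*$, and put $\delta=2R-|\zeta_*|$. By \eqref{e.schauder}, $|W'|\leq Cm\delta^{-N-1}$ in $B_{\delta/4}(\zeta_*)\cap\HH$. So for a small constant $c$,
\[
\tfrac12m\delta^{-N}\leq|W(\zeta_*+ic\delta)|\leq\ep(c\delta)^{-N}.
\]
Hence $m\leq C\ep$, and \eqref{e.schauder} finishes the proof.
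\end{proof}

\subsection{Uniqueness and continuity}

\begin{proposition}\label{p.unique}
For each $\theta\in I$ the set $\MM_\theta$ is totally ordered. The limit $S(u)=\lim_{x\cdot e_\theta\to\infty}(u(x)-x\cdot e_\theta)$ exists and is continuous on $\MM_\theta$. If $e_\theta$ is rational, $\MM_\theta$ is the set of periodic minimizers.
\end{proposition}

\begin{proof}
Write $e=e_\theta$.

\emph{Case 1: $e$ is rational.} Constants in this case may depend on $e$. We first show that
\begin{equation}\label{e.lipschitz}
0\leq u_{s'}-u_s\leq C(s'-s)\qquad\hbox{for }s<s'.
\end{equation}
Let $F$ parametrize $u_s$ with any base point, let $\tilde F$ parametrize $u_{s'}$, and put $Z=\tilde F^{-1}\circ F$. The harmonic function $\im(Z-\zeta)=(u_{s'}-u_s)\circ F$ is nonnegative and periodic, with mean $s'-s$. By Harnack's inequality it is comparable to $s'-s$ on $\{\eta\geq\eta_0\}$ for each $\eta_0>0$. Choose the base point of $\tilde F$ so that $\re Z(i)=0$. Then \eqref{e.schwarz} gives
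\[
|\tilde F-F|=|\tilde F(\zeta)-\tilde F(Z)|\leq C|Z-\zeta|\leq C(s'-s)/\eta\quad\hbox{in }B_3^+ .
\]
By Lemma~\ref{l.linear}, $|\tilde F(0)-F(0)|\leq C(s'-s)$. So \eqref{e.lipschitz} holds on $\Gamma_{u_s}$, and by the maximum principle in $\Omega_{u_s}$. The remaining points of $\Omega_{u_{s'}}$ lie on intermediate free boundaries, so it holds there too.

Define $P(x,z)=\grad u_{\sigma(x,z)}(x)$, using the gradient from the positive side when $z=0$. Then $P$ is continuous and $|P(x,0)|=Q(x)$. By the two-sided Harnack bound above, $P$ is locally Lipschitz in $\{z>0\}$. Differentiating $P(x,u_s(x))=\grad u_s(x)$ gives $\dv_xP+\frac12\partial_z|P|^2=0$ almost everywhere there. So $\mathcal P(x,z)=\int_0^zP(x,z')\,dz'$ satisfies $\dv_x\mathcal P=\frac12(Q^2-|P|^2)$ in distributions. Mollifying $\mathcal P$ in $x$ justifies the chain rule, and for Lipschitz $w\geq0$ we obtain
\begin{equation}\label{e.weierstrass}
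|\grad w|^2+Q^2\one_{\{w>0\}}=|\grad w-P(x,w)|^2\one_{\{w>0\}}+2\dv\big[\mathcal P(x,w(x))\big].
\end{equation}

Now let $u\in\MM_\theta$. Choose $s$ such that $\Gamma_{u_s}$ meets $\Gamma_u$, and choose $s_0<s$ with $u_{s_0}\leq u$. Let $\gamma$ be a logarithmic cutoff, equal to $s$ in $B_R$ and to $s_0$ outside $B=B_{R^2}$. Put $v(x)=u_{\gamma(x)}(x)$. By \eqref{e.lipschitz}, $|\grad v-P(x,v)|\leq C|\grad\gamma|$ almost everywhere in $\{v>0\}$. So \eqref{e.weierstrass} gives
\[
J(v;B)-J(u_{s_0};B)\leq C\int|\grad\gamma|^2\leq C/\log R .
\]
Since $\min(u,v)$ is a competitor for $u_{s_0}$ in $B$,
\[
J(\max(u,v);B)=J(u;B)+J(v;B)-J(\min(u,v);B)\leq J(u;B)+C/\log R .
\]
By Lemma~\ref{l.order}(iii), $u$ and $u_s$ are ordered. They touch, so $u=u_s$.

\emph{Case 2: $e$ is irrational.} We proceed in three steps.

{\bf Step 1.} \emph{The limit $S$ exists.} Let $u\in\MM_\theta$, $x_0\in\Gamma_u$ and $d=u-x\cdot e$. By \eqref{e.planelike}, $|\grad d|\leq C/T$ on $\{(x-x_0)\cdot e\geq T\}$ for large $T$. Given $\ep>0$, there is $L_\ep$ such that each point of $e^\perp$ is within $L_\ep$ of some $k\in\LL$ with $0<k\cdot e<\ep$. For such $k$, \eqref{e.birkhoff} gives $d(\cdot+k)\geq d-\ep$. So the oscillation of $d$ on the line $(x-x_0)\cdot e=T$ is at most $\ep+CL_\ep/T$. By the maximum principle the same holds above this line. Thus $S(u)$ exists. The convergence is uniform over $\MM_\theta$, so $S$ is continuous.

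{\bf Step 2.} \emph{If $u,u'\in\MM_\theta$ and $u'\leq u(\cdot+k)$ for all $k\in\LL$ with $k\cdot e>0$, then $u$ and $u'$ are ordered.} For each $z\geq0$ the set $\{u\leq z<u'\}$ is disjoint from its lattice translates, so its area is at most that of a period cell. Hence $\{u=0<u'\}$ has finite area, and the bounded function $\phi=(u'-u)_+$ satisfies $\int_{B_{2R}}\phi\leq CR$.

Let $\gamma$ equal $1$ in $B_R$, $\cos^2\big(\frac\pi2(\frac{|x|}R-1)\big)$ in $B_{2R}\setminus B_R$, and $0$ elsewhere. Then $|\grad\gamma|^2\leq CR^{-2}\gamma(1-\gamma)$. Put $w=u+\gamma\phi$ and $w'=u'-\gamma\phi$. We have
\[
|\grad w|^2+|\grad w'|^2-|\grad u|^2-|\grad u'|^2=-2\grad(\gamma\phi)\cdot\grad((1-\gamma)\phi)\leq CR^{-2}\phi^2 .
\]
Therefore, in $B_{2R}$,
\[
J(w)+J(w')-J(u)-J(u')\leq C/R+C\,|\{u=0<u'\}\setminus B_R|\to0 .
\]
Since $J(w')\geq J(u')$, Lemma~\ref{l.order}(iii) applies with $w_R=w$.

{\bf Step 3.} Let $u,u'\in\MM_\theta$ with $S(u')\leq S(u)$, and let
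\[
c_*=\inf\{k\cdot e:\ k\in\LL,\ u'\leq u(\cdot+k)\},
\]
which is finite by \eqref{e.planelike}. By \eqref{e.birkhoff}, $u'\leq u(\cdot+k)$ whenever $k\cdot e>c_*$. If $c_*\leq0$ we are done by Step 2.

Suppose $c_*>0$. Choose $k_n$ with $k_n\cdot e<c_*$ and $k_n\cdot e\to c_*$, and points $x_n$ with $u'(x_n)>u(x_n+k_n)$. By Step 1 the $x_n$ stay in a fixed strip. Choose $j_n\in\LL$ with $x_n-j_n$ bounded, and pass to limits
\[
\tilde u'=\lim u'(\cdot+j_n),\qquad \tilde u=\lim u(\cdot+j_n+k_n),\qquad\tilde x=\lim(x_n-j_n).
\]
Then $S(\tilde u)-S(\tilde u')\geq c_*>0$, and $\tilde u'\leq\tilde u(\cdot+k)$ whenever $k\cdot e>0$. By Step 2, $\tilde u'\leq\tilde u$. But $\tilde x\in\overline{\Omega_{\tilde u'}}$ and $\tilde u'(\tilde x)\geq\tilde u(\tilde x)$. Lemma~\ref{l.order}(i) gives $\tilde u'=\tilde u$, a contradiction.
\end{proof}

By Lemma~\ref{l.order}(i), each $x$ now lies on the free boundary of exactly one $u_{\theta,x}\in\MM_\theta$. Let $F_{\theta,x}$ be its parametrization based at $x$. By compactness and uniqueness, $F_{\theta,x}$ depends continuously on $(\theta,x)$ in $C^\infty_{\rm loc}(\overline\HH)$. Define
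\[
\nu_\theta(x)=\arg F_{\theta,x}'(0),
\]
using the branch of $\arg F'$ which tends to $\theta$ as $\eta\to\infty$. Then $\nu$ is continuous in $(\theta,x)$ and periodic in $x$, and $e_{\nu_\theta(x)}$ is the inward normal at $x$.

\subsection{Nearby directions cross once}

\begin{lemma}\label{l.crossing}
There is $\delta_0>0$ with the following property. Let $\theta_1,\theta_2\in I$ with $0<\theta_2-\theta_1<\delta_0$, and let $x_0\in\R^2$. Put $F_j=F_{\theta_j,x_0}$, $\Psi_j=F_j^{-1}$ and $\Omega_j=F_j(\HH)$. Then
\[
\arg\Psi_2\leq\arg\Psi_1\quad\hbox{in }\Omega_1\cap\Omega_2,
\]
where the arguments are taken in $(0,\pi)$.
\end{lemma}

\begin{proof}
Choose $\delta_0<\pi$ so small that $|\nu_{\theta_2}-\nu_{\theta_1}|<\pi$ everywhere. By continuity we may assume both directions are rational. Let $u_s$ and $\sigma$ belong to the direction $e_{\theta_1}$, write $u'=u_{\theta_2,x_0}$, and put
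\[
f(\zeta)=\sigma(F_2(\zeta),\eta)\qquad\hbox{on }\overline\HH .
\]

The function $f$ has no local extremum. Indeed, suppose it has one at $\zeta_0$, with value $s$. If $\zeta_0\in\HH$, then $u'$ and $u_s$ touch at $F_2(\zeta_0)$. If $\zeta_0\in\R$, their free boundaries are tangent there. The inward normals are not opposite, so they agree, and again $u'$ and $u_s$ are locally ordered and touch. In both cases Lemma~\ref{l.order}(i) gives $u'=u_s$, which is false.

We claim that $f$ is strictly decreasing on $\R$. Put $\vartheta=\theta_2-\theta_1$ and consider the strip $\{0\leq\eta\leq T\}$ for large $T$. By \eqref{e.Fasymp}, $f\to\mp\infty$ uniformly in the strip as $\xi\to\pm\infty$. At a point of the top line where $f=s$, we have $\partial_\xi(u_s\circ F_2)=\sin\vartheta+O(1/T)>0$. So on the top line $\{f<s\}$ is a right half-line and $\{f>s\}$ is a left half-line.

Suppose $\xi_1<\xi_2$ and $f(\xi_1)<s<f(\xi_2)$. As $f$ has no local minimum, the component of $\{f<s\}$ in the strip which contains $\xi_1$ is unbounded or reaches the top line. Either way it contains the right end of the strip. Likewise the component of $\{f>s\}$ containing $\xi_2$ contains the left end. These two connected open sets would have to meet, which is absurd. So $f$ is nonincreasing on $\R$. If it were constant on an interval, $u'$ and some $u_s$ would have the same Cauchy data on an arc, and would coincide. This proves the claim.

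It follows that $F_2(\xi)\notin\overline{\Omega_1}$ for $\xi<0$. Exchanging the two directions gives $F_1(\xi)\notin\overline{\Omega_2}$ for $\xi>0$. So apart from $x_0$, the boundary of $\Omega_1\cap\Omega_2$ lies in $F_2((0,\infty))\cup F_1((-\infty,0))$. On the first arc $\arg\Psi_2=0$, and on the second $\arg\Psi_1=\pi$. The maximum principle for bounded harmonic functions, with the exceptional points $x_0$ and $\infty$, gives the result.
\end{proof}

\section{Turning a free boundary about a point}\label{s.turning}

\subsection{Stability and Jacobi fields}
Let $F$ parametrize an element of $\MM_\theta$. Put $G=\log(|F'|Q(F))$ on $\overline\HH$. It vanishes on $\R$, and we set $\kappa=-\partial_\eta G|_\R$. For $\varphi\in C_c^\infty(\R;\C)$ define
\begin{equation}\label{e.form}
\BB(\varphi)=\frac1{2\pi}\iint\frac{|\varphi(\xi)-\varphi(\xi')|^2}{(\xi-\xi')^2}\,d\xi\,d\xi'+\int\kappa|\varphi|^2\,d\xi .
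\end{equation}

\begin{lemma}\label{l.stable}
The form $\BB$ is nonnegative.
\end{lemma}

\begin{proof}
In conformal coordinates the energy is $\int_\HH|\grad w|^2+e^{2G}\one_{\{w>0\}}$, and the minimizer is $\eta$. Let $0\leq\varphi\in C_c^\infty(\overline\HH)$ and compare with $(\eta-\ep\varphi)_+$. Its free boundary is a graph $\eta=g(\xi)$ with $g=\ep\varphi(\xi,g)$. The change of energy is
\begin{align*}
&\int_{\{\eta>g\}}\big(\ep^2|\grad\varphi|^2-2\ep\varphi_\eta\big)-\int_{\{0<\eta<g\}}(1+e^{2G})\\
&\qquad=\ep^2\int_\HH|\grad\varphi|^2+\int_\R\big(2g-2g+\kappa g^2\big)+O(\ep^3).
\end{align*}
So $\int_\HH|\grad\varphi|^2+\int_\R\kappa\varphi^2\geq0$. Approximating $|\varphi|$ removes the sign condition. Now apply this to cutoffs of the harmonic extension of a function on $\R$, whose Dirichlet integral is the first term in \eqref{e.form}.
\end{proof}

We call $H$ a \emph{rotation field} for $\kappa$ if it is holomorphic in $\HH$, smooth on $\overline\HH$, and
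\begin{equation}\label{e.field}
\re H\geq0,\qquad H(0)=1,\qquad \partial_\eta\phi=\kappa\phi\hbox{ on }\R,\hbox{ where }\phi=\re(\zeta H).
\end{equation}
The heart of the paper is the following inequality, proved in Section~\ref{s.jacobi}.

\begin{proposition}\label{p.jacobi}
Let $\kappa\in C^\infty(\R)$ be such that the form \eqref{e.form} is nonnegative, and let $H$ be a rotation field for $\kappa$. Then
\[
m(H):=\liminf_{R\to\infty}\re H(iR)\geq1,
\]
with equality only if $H\equiv1$.
\end{proposition}

Fix $x_0\in\R^2$. We now show that the solutions through $x_0$ generate rotation fields.

\begin{lemma}\label{l.loewner}
The map $\theta\mapsto t=\nu_\theta(x_0)$ is strictly increasing on $I$. As a function of $t$, the map $F_t=F_{\theta,x_0}$ is Lipschitz into $C^k(\overline{B_R^+})$ for all $k$ and $R$. For almost every $t$ it is differentiable in all these spaces, and
\begin{equation}\label{e.loewner}
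\partial_tF_t=i\zeta H_tF_t',
\end{equation}
where $H_t$ is a rotation field for the coefficient $\kappa$ of $F_t$.
\end{lemma}

\begin{proof}
Let $\theta_1<\theta_2$ be close. Use the notation of Lemma~\ref{l.crossing}, and put $t_j=\nu_{\theta_j}(x_0)$ and $W=F_2-F_1$. Where $F_1(\zeta)\in\Omega_2$, define
\[
Z=\Psi_2\circ F_1,\qquad\Lambda=\log\zeta-\log Z .
\]
Lemma~\ref{l.crossing} says that $\im\Lambda\geq0$. Put $\ep=|\Lambda(i)|$.

{\bf Step 1.} \emph{For each $R\geq1$, if $\theta_2-\theta_1$ is small enough depending on $R$, then}
\begin{equation}\label{e.Wbound}
\|W\|_{C^k(B_R^+)}\leq C(k,R)\,\ep .
\end{equation}
By Koebe's theorem and the bounds on $F_j'$, there are $c_0,c_1>0$ such that whenever $|W(\zeta)|\leq c_0\eta$, the map $Z$ sends $B_{c_1\eta}(\zeta)$ into $B_{\eta/2}(\zeta)$. Call such points \emph{good}. Since $\im\Lambda\geq0$, at a good point
\[
|\Lambda'|\leq\frac{2|\Lambda|}{c_1\eta},\qquad |W|=|F_2(\zeta)-F_2(Z)|\leq C|\zeta||\Lambda| .
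\]
For close directions, all points with $|\xi|\leq3R$ and $1\leq\eta\leq3R$ are good, and so $|\Lambda|\leq C(R)\ep$ there. Now descend vertically from $\xi+i$. As long as the points are good, Gronwall's inequality gives $|W|\leq C(R)\ep\eta^{-N}$ with $N=\max(1,2/c_1)$. Suppose this descent stops at height $\eta_*>0$. Then $c_0\eta_*=|W(\xi+i\eta_*)|\leq C\ep\eta_*^{-N}$. Since $W'$ is bounded, for $\eta<\eta_*$ we have $|W|\leq C\eta_*\leq C\ep\eta^{-N}$. So $|W|\leq C\ep\eta^{-N}$ throughout $B_{3R}^+$, and Lemma~\ref{l.linear} gives \eqref{e.Wbound}. In particular $\ep>0$.

{\bf Step 2.} Take any sequence of pairs with $\theta_2-\theta_1\to0$. Along a subsequence, $F_1\to F$ and $W/\ep\to V$ in $C^\infty_{\rm loc}(\overline\HH)$. Since $V(0)=0$, we can write $V=i\zeta HF'$ with $H$ holomorphic in $\HH$ and smooth on $\overline\HH$. From $F_2(Z)=F_1(\zeta)$ we get $\Lambda/\ep\to iH$ in $\HH$. So $\re H\geq0$ and $|H(i)|=1$. Also
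\[
\log\big(F_2'(0)/F_1'(0)\big)=i(t_2-t_1),
\]
because both derivatives have modulus $1/Q(x_0)$. So $H(0)=\lim(t_2-t_1)/\ep$ is real.

Put $\Phi=\zeta H$ and $\phi=\re\Phi$. Linearizing \eqref{e.beurling} gives, on $\R$,
\[
0=\re(V'/F')+\grad\log Q(F)\cdot V=\re(i\Phi')+\grad G\cdot(i\Phi)=\partial_\eta\phi-\kappa\phi .
\]
The last step uses $\partial_\xi G=0$ on $\R$. With $H=h+i\tilde h$, this reads
\begin{equation}\label{e.heq}
\xi\,\partial_\eta h-\tilde h=\kappa\,\xi h\quad\hbox{on }\R .
\end{equation}
Differentiating at $\xi=0$ and using $\partial_\xi\tilde h=-\partial_\eta h$, we find $2\partial_\eta h(0)=\kappa(0)h(0)$. If $h(0)=0$, Hopf's lemma forces $h\equiv0$. Then $H\equiv H(0)=0$, contrary to $|H(i)|=1$. Hence $H(0)>0$, and $H/H(0)$ is a rotation field.

{\bf Step 3.} Since the sequence in Step 2 was arbitrary, there is $c>0$ with $t_2-t_1\geq c\ep$ for all sufficiently close pairs. With \eqref{e.Wbound} this gives the monotonicity and the Lipschitz bounds. For almost every $t$, the derivative $\partial_tF_t(\zeta)$ exists for all $\zeta$ in a countable dense set. For such $t$ the difference quotients converge in $C^\infty_{\rm loc}(\overline\HH)$, by compactness. Step 2 identifies the limit.
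\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{t.rotation}]
Only the upper bound in \eqref{e.rotation} remains. Fix $x_0$, and let $\theta_1<\theta_2$ in $I$ correspond to $t_1<t_2$. We claim that
\begin{equation}\label{e.integrated}
\theta_2-\theta_1\geq\int_{t_1}^{t_2}m(H_t)\,dt .
\end{equation}
Suppose first that $\vartheta=\theta_2-\theta_1$ is small, and put $x_R=x_0+Re_{\theta_1}$. By \eqref{e.Fasymp}, uniformly for $t\in[t_1,t_2]$,
\[
\Psi_t(x_R)=iRe^{-i(\theta(t)-\theta_1)}+O(\log R)\qquad\hbox{as }R\to\infty .
\]
By \eqref{e.loewner}, $\partial_t\log\Psi_t=-iH_t(\Psi_t)$. Integrating the imaginary part and using Harnack's inequality,
\begin{align*}
\vartheta+o(1)=\arg\Psi_{t_1}(x_R)-\arg\Psi_{t_2}(x_R)&=\int_{t_1}^{t_2}\re H_t(\Psi_t(x_R))\,dt\\
&\geq(1-C\vartheta-o(1))\int_{t_1}^{t_2}\re H_t(iR)\,dt .
\end{align*}
Fatou's lemma gives \eqref{e.integrated} up to the factor $1-C\vartheta$. Summing over finer and finer partitions of an arbitrary interval removes this factor.

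By Lemma~\ref{l.stable} and Proposition~\ref{p.jacobi}, we obtain $t_2-t_1\leq\theta_2-\theta_1$. Suppose equality holds. Then $H_t\equiv1$ for almost every $t\in[t_1,t_2]$, and we may shrink the interval so that $t_2-t_1<\pi$. Integrating \eqref{e.loewner} gives
\[
F_{t_1+\omega}(r)=F_{t_1}(re^{i\omega})\qquad\hbox{for }r>0,\ 0\leq\omega\leq t_2-t_1 .
\]
So \eqref{e.beurling} for $F_{t_1+\omega}$ shows that $|F_{t_1}'|\,Q(F_{t_1})=1$ in the whole sector $0<\arg\zeta<t_2-t_1$. This sector contains arbitrarily large discs on which $\eta$ is arbitrarily large. On them $|F_{t_1}'|$ is close to $1$, and by Koebe's theorem their images contain period cells. Hence $Q\equiv1$, contrary to assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Suppose the conclusion fails for the half-circle given by $I=[\theta_0,\theta_0+\pi]$. By Proposition~\ref{p.gap}, all its rational directions are foliated. Theorem~\ref{t.rotation} then gives
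\[
0<\nu_{\theta_0+\pi}(x)-\nu_{\theta_0}(x)<\pi\qquad\hbox{for every }x .
\]
So if $F$ parametrizes an element of $\MM_{\theta_0+\pi}$, the curve $\xi\mapsto F(\xi)$ crosses each free boundary of $\MM_{\theta_0}$ transversally, always into the positivity set. Consequently $u_{\theta_0,F(\xi)}$ is strictly decreasing in $\xi$.

Put $e=e_{\theta_0}$ and $\Sigma(x)=S(u_{\theta_0,x})$. This function is continuous, and $\Sigma(x+k)=\Sigma(x)-k\cdot e$ for $k\in\LL$. Each of its level sets has finite area. Indeed a level set is a curve if $e$ is rational, and is disjoint from its lattice translates if $e$ is irrational.

The function $\Sigma(F(\xi))$ is nonincreasing, and it is bounded because $F(\xi)\cdot e$ is bounded. So it converges as $\xi\to\infty$. Replacing $F$ by a limit of lattice translates of $F(\cdot+n)$, we may assume that $\Sigma(F(\xi))$ is constant.

Now $F(\xi)$ lies strictly between the free boundaries of $u_{\theta_0,F(\xi+1)}$ and $u_{\theta_0,F(\xi-1)}$. By compactness modulo $\LL$, its distance from both is at least some $r>0$ independent of $\xi$. Since $S$ is monotone, $\Sigma$ is constant between these two curves. So $\Sigma$ is constant on the $r$-neighborhood of $F(\R)$. This neighborhood has infinite area, a contradiction.
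\end{proof}

\section{The inequality for Jacobi fields}\label{s.jacobi}

\begin{proof}[Proof of Proposition~\ref{p.jacobi}]
Write $H=h+i\tilde h$ and $m=m(H)$. We may assume $m<\infty$. Then the Herglotz representation of $H$ has no linear term:
\begin{equation}\label{e.herglotz}
H(\zeta)=\frac1{\pi i}\int\Big(\frac1{\xi'-\zeta}-\frac{\xi'}{1+\xi'^2}\Big)h(\xi')\,d\xi'+i\,\mathrm{const},\qquad\int\frac{h(\xi)}{1+\xi^2}\,d\xi<\infty .
\end{equation}
In particular $H(iT)=o(T)$ as $T\to\infty$. Also $-\partial_\eta h=|D|h$ on $\R$, where
\[
|D|h(\xi)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{h(\xi)-h(\xi')}{(\xi-\xi')^2}\,d\xi' .
\]
The boundary condition in \eqref{e.field}, written as \eqref{e.heq}, becomes
\begin{equation}\label{e.Lh}
|D|h+\kappa h=-\tilde h/\xi\quad\hbox{on }\R .
\end{equation}
The right side is smooth because $\tilde h(0)=0$.

{\bf Step 1.} \emph{Eliminating $\kappa$.} Write $[\gamma]=\gamma(\xi)-\gamma(\xi')$. For $\gamma\in C_c^\infty(\R;\C)$ we have the pointwise identity
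\[
|[\gamma h]|^2=h(\xi)h(\xi')|[\gamma]|^2+[h]\,[|\gamma|^2h].
\]
Insert it in \eqref{e.form}, use \eqref{e.Lh}, and polarize. The Hermitian form associated with $\BB$ then satisfies
\begin{equation}\label{e.ground}
\BB(\gamma_1h,\gamma_2h)=\frac1{2\pi}\iint h(\xi)h(\xi')\frac{[\gamma_1]\overline{[\gamma_2]}}{(\xi-\xi')^2}\,d\xi\,d\xi'-\int\gamma_1\overline{\gamma_2}\,\frac{h\tilde h}{\xi}\,d\xi .
\end{equation}

{\bf Step 2.} \emph{Rational test functions.} For $r>0$ put $\gamma_r(\xi)=ir/(\xi+ir)$ and $H_r=H(ir)$. Fix a smooth $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and put $\chi_T=\chi(\cdot/T)$. We claim that $\BB(\chi_T\gamma_rh,\chi_T\gamma_Rh)$ converges as $T\to\infty$ to
\begin{equation}\label{e.K}
K(r,R)=\frac\pi2\left[\frac{rR}{(r+R)^2}\big(H_R+\overline{H_r}\big)^2+\frac{rH_R^2+R\,\overline{H_r}^{\,2}}{r+R}-1\right].
\end{equation}

Consider the first term of \eqref{e.ground}. Uniformly in $T\geq1$,
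\[
|[\chi_T\gamma_r]|\leq\frac{C(r)|\xi-\xi'|}{(1+|\xi|)(1+|\xi'|)} .
\]
So dominated convergence removes the cutoff. The remaining kernel factorizes, and by \eqref{e.herglotz} the limit is
\[
\frac{rR}{2\pi}\left(\int\frac{h(\xi)\,d\xi}{(\xi+ir)(\xi-iR)}\right)^2=\frac\pi2\,\frac{rR}{(r+R)^2}\big(H_R+\overline{H_r}\big)^2 .
\]

For the second term, put $Y=(H^2-1)/\zeta$. It is holomorphic in $\HH$, and it is smooth on $\overline\HH$ because $H(0)=1$. On $\R$ we have $h\tilde h/\xi=(Y-\overline Y)/4i$. We show that
\begin{equation}\label{e.residue}
\lim_{T\to\infty}\int\chi_T^2\,\frac{rR\,Y(\xi)}{(\xi+ir)(\xi-iR)}\,d\xi=\frac{2\pi}{i}\,\frac{r}{r+R}\,(H_R^2-1).
\end{equation}
The right side is $2\pi i$ times the residue at $iR$. To justify closing the contour, extend $\psi=\chi^2$ to the plane by
\[
\tilde\psi=\big(\psi+i\eta\psi'-\tfrac12\eta^2\psi''\big)(\xi)\,\chi(\eta).
\]
Then $\bar\partial[\tilde\psi(\zeta/T)]$ is supported in $\{T\leq|\zeta|\leq3T\}$ and is bounded by $C\eta^2/T^3$. By the Cauchy--Pompeiu formula and \eqref{e.schwarz}, the error in \eqref{e.residue} is at most
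\[
C(r,R)\int_{B_{3T}^+}\frac{\eta^2}{T^3}\cdot\frac1{T^3}\cdot\frac{T^2}{\eta^2}\big(1+|H(iT)|^2\big)\leq C(r,R)\,\frac{1+|H(iT)|^2}{T^2}\to0 .
\]
This proves \eqref{e.residue}. The integral containing $\overline Y$ is obtained from it by conjugating and exchanging $r$ and $R$. So the second term of \eqref{e.ground}, with its sign, tends to
\[
\frac\pi2\left[\frac r{r+R}(H_R^2-1)+\frac R{r+R}\big(\overline{H_r}^{\,2}-1\big)\right],
\]
and \eqref{e.K} follows.

{\bf Step 3.} \emph{Averaging over separated scales.} Since $\BB\geq0$,
\[
0\leq K(R,R)=\frac\pi2\big[2h(iR)^2-\tilde h(iR)^2-1\big].
\]
Take a sequence of radii tending to infinity along which $h(iR)\to m$. By this inequality, $H_R$ and $K(R,R)$ are bounded along the sequence. So for fixed $r$, as $R\to\infty$ along it,
\[
\re K(r,R)\to\frac\pi2\big(\re H_r^2-1\big)\leq\frac\pi2\big(h(ir)^2-1\big).
\]
Given $n$, we can therefore choose $n\leq R_1<\dots<R_n$ from the sequence, one after another, so that
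\[
\re K(R_j,R_l)\leq\frac\pi2(m^2-1)+\frac1n\qquad\hbox{for }j<l .
\]
Put $\varphi_n=\chi_Th\cdot\frac1n\sum_j\gamma_{R_j}$, with $T\geq n$ large. The $n$ diagonal terms of $\BB(\varphi_n)$ contribute $O(1/n)$, so
\begin{equation}\label{e.final}
0\leq\BB(\varphi_n)\leq\frac\pi2(m^2-1)+O(1/n).
\end{equation}
Letting $n\to\infty$ gives $m\geq1$.

{\bf Step 4.} \emph{Equality.} Suppose $m=1$. Then $\BB(\varphi_n)\to0$ by \eqref{e.final}. By the Cauchy--Schwarz inequality, $\BB(\varphi_n,\varphi)\to0$ for every real $\varphi\in C_c^\infty(\R)$. On the other hand $|\varphi_n|\leq h$, $\varphi_n\to h$ pointwise, and $|D|\varphi=O(\xi^{-2})$ at infinity. By dominated convergence and \eqref{e.Lh},
\[
\BB(\varphi_n,\varphi)=\int\varphi_n\,(|D|\varphi+\kappa\varphi)\to\int h\,(|D|\varphi+\kappa\varphi)=-\int\varphi\,\frac{\tilde h}{\xi} .
\]
So $\tilde h=0$ on $\R$. By reflection $H$ extends to an entire function with nonnegative real part. Hence it is constant, and $H\equiv H(0)=1$.
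\end{proof}

\end{document}
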